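\documentclass[12pt]{amsart}
\usepackage{amssymb}
\usepackage{enumitem}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{section}

\newcommand{\ga}{\Gamma}
\newcommand{\G}{\mathbf G}
\newcommand{\R}{\mathbb R}
\newcommand{\Q}{\mathbb Q}
\newcommand{\Z}{\mathbb Z}
\newcommand{\X}{\mathcal X}
\newcommand{\EE}{\mathcal E}
\newcommand{\FF}{\mathcal F}
\newcommand{\PP}{\mathcal P}
\newcommand{\TT}{\mathcal T}
\newcommand{\VV}{\mathcal V}
\newcommand{\rank}{\text{-rank}\:}
\DeclareMathOperator{\SL}{\mathbf{SL}}
\DeclareMathOperator{\Ad}{Ad}
\DeclareMathOperator{\Rad}{Rad}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\Hom}{Hom}

\begin{document}

\title[Commensurated Subgroups]{The Commensurated Subgroups and Totally
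Disconnected Completions of $S$-Arithmetic Groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove the Margulis-Zimmer conjecture over number fields: if $\ga$ is an
$S$-arithmetic subgroup of an almost simple group of $S$-rank at least two,
then every commensurated subgroup of $\ga$ is finite or $S'$-arithmetic for
some $S'\subseteq S$. There is no hypothesis on the rank over the number
field or at the infinite places, so the theorem covers $\SL_2(\Z[1/p])$ and
the irreducible higher rank lattices in $p$-adic groups. It follows that,
up to quasi-isometry, products of Bruhat-Tits buildings are the only locally
finite complexes on which $\ga$ acts cocompactly with infinite stabilizers.
It also follows that a nondiscrete totally disconnected completion of $\ga$
can differ from an adelic one only through the congruence subgroup kernel.
\end{abstract}
\maketitle

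\section{Introduction}

An $S$-arithmetic group $\ga$ acts properly on a space $X$, the product of a
symmetric space and of one Bruhat-Tits building for each finite place in
$S$. The stabilizer in $\ga$ of a face of one of these buildings is again
arithmetic, for a smaller set of places. This permits arguments by induction
on $S$. Borel and Serre \cite{BS} compactify $\ga\backslash X$ in this way,
and Ji, Murty, Saper and Scherk \cite{JMSS} compute the fundamental group of
its reductive Borel-Serre compactification. The latter authors observe that
in higher rank this fundamental group recovers the congruence subgroup
kernel, which compares two totally disconnected completions of the group of
rational points.

Behind these results lies a more basic question. On which locally finite
complexes can $\ga$ act? In other words, in which totally disconnected
locally compact groups can $\ga$ have dense image? Discrete groups are
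covered by Margulis's normal subgroup theorem, and compact groups are the
subject of the congruence subgroup problem. For all the others, Margulis and
Zimmer conjectured in the late 1970s that the buildings account for
everything (see \cite{SW}). We prove their conjecture over number fields.

The rest of this section gives the precise statement. Section 2 collects
facts about $S$-arithmetic lattices. Section 3 attaches exponents and
contraction subgroups to an action of $\ga$ on a totally disconnected group.
Sections 4 and 5 prove vanishing theorems for the exponents, at infinite and
at finite places. Section 6 states the main theorem and derives its
corollaries, and section 7 contains the proof.

\subsection{$S$-arithmetic groups and commensurated subgroups}

Let $k$ be a number field and $S$ a finite set of places containing the set
$S_\infty$ of infinite places. Let $\G$ be a connected, absolutely almost
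simple, simply connected $k$-group. A subgroup of $\G(k)$ is
\emph{$S$-arithmetic} if it is commensurable with the group of $S$-integral
points. Put $S\rank\G=\sum_{v\in S}k_v\rank\G$.

A subgroup $\Lambda\subseteq\ga$ is \emph{commensurated} if
$\Lambda\cap\gamma\Lambda\gamma^{-1}$ has finite index in $\Lambda$ for every
$\gamma\in\ga$. If $\ga$ is $S$-arithmetic, its finite subgroups are
commensurated, and so are its $S'$-arithmetic subgroups for
$S_\infty\subseteq S'\subseteq S$. The \emph{Margulis-Zimmer conjecture} says
that there are no others when $S\rank\G\ge2$.

Venkataramana \cite{Ve} proved this for arithmetic groups of $\Q$-rank at
least two. Shalom and Willis \cite{SW} proved it for Chevalley groups, except
$\SL_2$ over $\Q$ and over imaginary quadratic fields. Recently Shalom,
Venkataramana and Willis \cite{SVW} proved it whenever $k\rank\G>0$ and
$S_\infty\rank\G\ge2$. These proofs depend on unipotent elements. They leave
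open the cocompact groups and the groups with $S_\infty\rank\G\le1$; the case
of $\SL_2(\Z[1/p])$ is singled out in \cite{SVW}. Fisher, Mj and van Limbeek
\cite{FMvL} treat those commensurated subgroups which are normal in an
$S'$-arithmetic subgroup.

\subsection{Results}

Our main result (Theorem~\ref{thmMain}) is that the conjecture holds
whenever $S\rank\G\ge2$. For example, an infinite commensurated subgroup of
$\SL_2(\Z[1/p])$ has finite index or is commensurable with $\SL_2(\Z)$. An
infinite commensurated subgroup of a lattice in $\SL_n(\Q_p)$, $n\ge3$, has
finite index. Function fields are not treated here.

A commensurated subgroup $\Lambda$ gives a totally disconnected completion
$L$ of $\ga$. We measure by \emph{exponents} the rate at which $\ga$
displaces compact open subgroups. We show that the relevant exponents vanish
and that the relevant part of $L$ has property (T). Together these facts
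reduce the problem to the normal subgroup theorem. At an infinite place the
exponents vanish because they are logarithms of rational numbers and also
vary linearly along one-parameter subgroups. Most of the work concerns
$S_\infty\rank\G\le1$. When this rank is zero the exponents need not vanish,
and we play them off against the exponential growth of $\Lambda$
(\S\ref{secFinite}). When $\Lambda$ lies in a lattice of rank one,
property (T) is obtained from Hecke operators (\S\ref{ssecT}).

Several ideas are borrowed. The use of $L$ goes back to Margulis and Zimmer,
and the kernel $N$ of \S\ref{ssecCompletion} appears in \cite{FMvL}. The plan
of first killing exponents and then using property (T) follows the work of
Brown, Fisher and Hurtado \cite{BFH} on Zimmer's conjecture.
Proposition~\ref{propContraction} is a version for cocycles of the formula of
Baumgartner and Willis \cite{BW} for the scale \cite{Wi} of one
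automorphism. Property (T) for products is obtained as in \cite{Sh}, and
unipotent elements are handled as in \cite{SW}.

\begin{rem}
The theorem gives the congruence subgroup kernel, and with it the
fundamental group computed in \cite{JMSS}, a universal property. This is
explained in the Appendix.
\end{rem}

\section{$S$-arithmetic lattices}

From now on $S\rank\G\ge2$ and $\ga$ is $S$-arithmetic. Except in
\S\ref{secMain} and the Appendix, $\ga$ is torsion-free.

\subsection{Notation}
Put $G_v=\G(k_v)$. Let $\Sigma$ be the set of $v\in S$ for which $G_v$ is
noncompact, and $\Sigma_\infty=\Sigma\cap S_\infty$. For $v\in\Sigma$ fix a
maximal split torus of $G_v$, a set of simple roots, and a maximal compact
subgroup $K_v$ adapted to the torus and special if $v$ is finite. For
$T\subseteq\Sigma$ put $G_T=\prod_{v\in T}G_v$ and $K_T=\prod_{v\in T}K_v$.
Write $G=G_\Sigma$ and $K=K_\Sigma$. Let $|g|$ be the word length on $G$
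for a compact generating set.

For each simple root $\alpha$ of each $G_v$ choose an element $a_\alpha$ of
the split torus of $G_v$ with $|\alpha(a_\alpha)|>1$, on which the other
simple roots are trivial. For infinite $v$ we take $a_\alpha$ in a
one-parameter subgroup $a_\alpha^s$ with these properties for all $s>0$.
Since the rank is at least two, the centralizer of $a_\alpha$ in $G$ contains
a noncompact semisimple group, and hence a discrete nonabelian free group.

We use the following known facts.
\begin{enumerate}[label=(A\arabic*)]
\item\label{A1} $\ga$ is a finitely generated lattice in $G$, cocompact if
$\Sigma_\infty=\emptyset$, and dense in $G_T$ for each $T\subsetneq\Sigma$.
Its nontrivial normal subgroups have finite index \cite{Ma}. In particular
$\Hom(\ga,\R)=0$.
\item\label{A2} The word length of $\gamma$ in $\ga$ is $O(|\gamma|)$
\cite{LMR}. There is a Borel set $D$ with $G=\coprod_\gamma\gamma D$ such
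that, for each $g\in G$, the word length of the element $\gamma$ defined by
$xg\in\gamma D$ is a square integrable function of $x\in D$ \cite[\S2]{Sh}.
If $\Sigma_\infty=\emptyset$ we take for $D$ a finite union of cosets $gK$,
one of which is $K$.
\item\label{A3} (Howe-Moore.) The matrix coefficients of a unitary
representation of $G_v$ without invariant vectors vanish at infinity.
\end{enumerate}
Give $\X=\ga\backslash G$ its invariant probability measure and put
$(\pi(g)f)(x)=f(xg)$. Let $L^2_0\subset L^2(\X)$ consist of the functions of
integral zero. Averaging over a compact subgroup $J\subset G$ is denoted by
$e_J$. By \ref{A1} and \ref{A3} the action of $G$ on $\X$ is mixing.

Call $T\subseteq\Sigma$ \emph{admissible} if it is nonempty and contains
$\Sigma_\infty$. We then write
\[
H=G_T,\quad H'=G_{\Sigma\setminus T},\quad K'=K_{\Sigma\setminus T},\quad
\ga_T=\ga\cap(H\times K').
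\]
The group $\ga_T$ is $(S_\infty\cup T)$-arithmetic. It is a finitely
generated irreducible lattice in $H$, and $\X=\ga_T\backslash(H\times K')$.

\subsection{Spectral gap}

\begin{lem}\label{lemGap}
No $G_v$, $v\in\Sigma$, has almost invariant vectors in $L^2_0$. Moreover:
\begin{enumerate}[label=\textup{(\alph*)}]
\item The centralizer of each $a_\alpha$ carries a finitely supported
probability measure $\mu$ such that $\pi(\mu)$ has norm less than $1$ on
$L^2_0$.
\item There are $C,\kappa>0$ such that, if $T$ consists of finite places,
$J\subseteq K_T$ is an open subgroup, and $f,f'\in L^2_0$ are $J$-invariant,
then
\[
|\langle\pi(g)f,f'\rangle|\le C[K_T:J]\,e^{-\kappa|g|}\,\|f\|\,\|f'\|
\qquad(g\in G_T).
\]
\end{enumerate}
\end{lem}

\begin{proof}
For congruence groups the first assertion is Clozel's theorem \cite{Cl}. In
general $\X$ is a cover, of finite degree $d$, of the quotient $\X_1$ by a
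congruence group. Suppose that $\xi_n\in L^2_0$ are real unit vectors, almost
invariant under $G_v$. They tend weakly to $0$, so we can choose $d+1$ of
them which are as nearly invariant and as nearly orthogonal as we like. For
$\xi=\xi_i$ or $\xi_i+\xi_j$, the norm of $\xi$ on the fibers is an almost
invariant function on $\X_1$, and is therefore close to the constant
$\|\xi\|$. Some fiber then carries $d+1$ nearly orthonormal functions, which
is impossible.

The first assertion implies that a tensor power of $L^2_0$ is weakly
contained in the regular representation of $G$ \cite[Ch.~5]{GN}. Restriction
to a discrete free subgroup gives (a). The bound of \cite{CHH} by the
Harish-Chandra function gives (b).
\end{proof}

Let $T$ be admissible. Fix a Borel fundamental domain $D_T$ for $\ga_T$ in
$H$ such that each compact set meets only finitely many of its translates.
Fix a compact symmetric neighborhood $\Delta$ of $1$ which generates $H$.
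Choose $x\in D_T$ and $s_1,s_2,\ldots\in\Delta$ uniformly and independently,
and define a random element $\gamma_n\in\ga_T$ by
$xs_1\cdots s_n\in\gamma_nD_T$.

\begin{lem}\label{lemWalk}
If a unitary representation $\sigma$ of $\ga_T$ has no almost invariant
vectors, then there is $q<1$ such that
$|\mathbb E\langle\sigma(\gamma_n)\xi,\xi'\rangle|\le q^n\|\xi\|\|\xi'\|$ for
all $\xi,\xi'$ and $n$.
\end{lem}

\begin{proof}
By Lemma~\ref{lemGap}, $H$ has a spectral gap on $\ga_T\backslash H$. Hence
the representation of $H$ induced from $\sigma$ has no almost invariant
vectors \cite[III.1.11]{Ma}, and averaging over $\Delta$ has norm $q<1$ on
it. The expectation is a matrix coefficient of the $n$th power of this
operator.
\end{proof}

\section{Totally disconnected groups}

In this section $N$ is a second countable, totally disconnected, locally
compact group.

\subsection{Compact open subgroups}
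We use two structural facts.
\begin{enumerate}[label=(B\arabic*)]
\item\label{B1} Let $V\subset N$ be a compact open subgroup. If the indices
$[V:V\cap gV]$ are bounded as $g$ runs over a group of automorphisms, then
this group preserves some compact open subgroup \cite{BL}.
\item\label{B2} A locally compact group is \emph{locally elliptic} if each
compact subset lies in a compact subgroup. There is a largest closed locally
elliptic normal subgroup $\Rad N$, and $\Rad(N/\Rad N)=1$ \cite[\S4.D]{CH}.
\end{enumerate}
The closure of an increasing union $Y$ of compact subgroups of $N$ is locally
elliptic. Indeed, let $V$ be a compact open subgroup of $\overline Y$. Each
compact subset of $\overline Y$ lies in a set $VEV=EV$ with $E\subset Y$
finite and symmetric, and $\langle E\rangle V$ is then a compact group.

For any subgroup $Y\subseteq N$ and compact open subgroups $V,W$, put
\[
i_Y(V,W)=\log\frac{[Y\cap V:Y\cap V\cap W]}{[Y\cap W:Y\cap V\cap W]}\ .
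\]
Then $i_Y(V,W)+i_Y(W,W')=i_Y(V,W')$. The numerator counts the cosets of
$V\cap W$ in $V$ which meet $Y$, and similarly for the denominator. These
cosets are compact and open. Therefore $i_Y=i_{\overline Y}$, and $i_Y(V,W)$
is continuous along increasing unions of subgroups and along decreasing
intersections of closed subgroups.

\subsection{Exponents}
Let $\ga$ act on $N$ by automorphisms. By \ref{A1} it preserves Haar measure.
Fix a compact open subgroup $U$. The function
$\ell(\gamma)=\log[U:U\cap\gamma U]$ is symmetric and subadditive. Put
$U_g=\gamma U$ for $g\in\gamma D$, and for $x=\ga g\in\X$ and $h\in G$ put
\[
F(x,h)=\log[U_g:U_g\cap U_{gh}]=\log[U_{gh}:U_g\cap U_{gh}].
\]
We have $F(x,hh')\le F(x,h)+F(xh,h')$, and $F(\cdot,h)\in L^2(\X)$ by
\ref{A2}. The function $h\mapsto\int F(x,h)\,dx$ is measurable, finite and
subadditive, hence locally bounded. The \emph{exponent} of $h$ is
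\[
\chi(h)=\lim_{n\to\infty}\frac1n\int_\X F(x,h^n)\,dx .
\]

\begin{lem}\label{lemZero}
Let $T$ be admissible, and suppose $\chi(a_\alpha)=0$ for all simple roots of
$H$. Then $\ell(\gamma_n)/n\to0$ in probability, and $\ga_T$ has almost
invariant vectors in $L^2(N)$.
\end{lem}

\begin{proof}
The Cartan decomposition and subadditivity give $\int F(x,h)\,dx=o(|h|)$ for
$h\in H$. Replacing $D$ by $D_T\times K'$ changes $F(x,h)$ by at most
$u(x)+u(xh)$, for some finite measurable function $u$ on $\X$. This gives the
first claim. The normalized characteristic function of $U$ has matrix
coefficient $e^{-\ell}$, so the second claim follows from
Lemma~\ref{lemWalk}.
\end{proof}

\subsection{Contraction subgroups}\label{ssecContraction}
Let $a\in G$ and let $B\subset G$ be a countable subgroup containing $a$. For
$g\in G$ and a nonempty finite set $E\subset B$, put
\[
Y_E(g)=\bigcup_{m\ge0}\ \bigcap_{n\ge m}\ \bigcap_{e\in E}U_{ga^ne}\ ,
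\qquad Y(g)=\bigcap_E\overline{Y_E(g)}\ .
\]
Clearly $Y(\gamma g)=\gamma Y(g)$. If $b\in B$ commutes with $a$, then
$Y_E(gb)=Y_{bE}(g)$, and so $Y(gb)=Y(g)$. Therefore
\begin{equation}\label{eqBeta}
\beta(x,b)=i_{Y(g)}(U_{gb},U_g),\qquad x=\ga g,
\end{equation}
satisfies the cocycle identity $\beta(x,bb')=\beta(x,b)+\beta(xb,b')$ on the
centralizer of $a$ in $B$. It is measurable by the continuity properties of
$i_Y$, and $|\beta|\le F$.

\begin{prop}\label{propContraction}
$\displaystyle\int_\X\beta(x,a)\,dx=\chi(a)$.
\end{prop}

\begin{proof}
By dominated convergence it is enough to prove this with $Y_E$ in place of
$Y$, for each $E$ containing $1$. Put
\[
V_n=\bigcap_{e\in E}U_{ga^ne},\qquad V_{[i,j]}=\bigcap_{i\le n\le j}V_n,
\qquad W_m=\bigcap_{n\ge m}V_n .
\]
The logarithms of the indices below are integrable functions of $x=\ga g$.
Their integrals do not change when all subscripts are shifted, since $a$
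preserves the measure. In particular $i_{Y_E}(U_{ga},V_1)$ and
$i_{Y_E}(U_g,V_0)$ have the same integral. So we must show that
$\int i_{Y_E}(V_1,V_0)=\chi(a)$.

Let $d_m=\int\log[W_m:W_m\cap V_0]$. Then
$\int i_{W_m}(V_1,V_0)=d_m-d_{m-1}$. Since $Y_E$ is the increasing union of
the $W_m$, it follows that
\[
\int i_{Y_E}(V_1,V_0)=\lim_{m\to\infty}d_m/m .
\]
On the other hand $d'_m=\int\log[V_m:V_m\cap V_0]$ differs from
$\int F(x,a^m)\,dx$ by a bounded amount. It remains to see that
$d'_m-d_m=o(m)$.

Intersecting with $W_m$ can only decrease an index. Thus
$[W_m:W_m\cap V_0]\le[V_m:V_m\cap V_0]$ and
$[W_m\cap V_0:W_0]\le[V_m\cap V_0:V_{[0,m]}]$, which gives
\[
1\le\frac{[V_m:V_m\cap V_0]}{[W_m:W_m\cap V_0]}
\le\frac{[V_m:V_{[0,m]}]}{[W_m:W_0]}\ .
\]
Put $h_j=\int\log[V_{[1,j]}:V_{[0,j]}]$ and $h=\int\log[W_1:W_0]$. Factoring
the two indices on the right into $m$ steps, we get
$0\le d'_m-d_m\le\sum_{j=1}^m(h_j-h)$. Finally $h_j\to h$, because the
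compact groups $V_{[1,j]}$ decrease to $W_1$.
\end{proof}

The next lemma is a standard consequence of the spectral gap.

\begin{lem}\label{lemCocycle}
Let $a=a_\alpha$. Let $M$ be a subgroup of its centralizer which contains $a$
and the support of the measure $\mu$ of Lemma~\ref{lemGap}. Let
$\sigma\colon\X\times M\to\R$ be a cocycle with each $\sigma(\cdot,b)$ in
$L^2(\X)$. Then there is $\psi\in L^2_0$ such that for each $b\in M$ and
almost every $x$,
\[
\sigma(x,b)=\int\sigma(\cdot,b)+\psi(xb)-\psi(x).
\]
\end{lem}

\begin{proof}
Let $\sigma_0(b)$ be the component of $\sigma(\cdot,b)$ in $L^2_0$. As $a$
and $b$ commute, $(\pi(b)-1)\sigma_0(a)=(\pi(a)-1)\sigma_0(b)$. Averaging
over $\mu$ gives $\sigma_0(a)=(\pi(a)-1)\psi$, where
$\psi=(\pi(\mu)-1)^{-1}\int\sigma_0\,d\mu$. For any $b$, the vector
$\sigma_0(b)-(\pi(b)-1)\psi$ is then fixed by $a$, so it is zero.
\end{proof}

\section{Vanishing of the exponents: the archimedean case}

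\begin{prop}\label{propInfinite}
For every action of $\ga$ on $N$ and every simple root $\alpha$ at an
infinite place, $\chi(a_\alpha)=0$.
\end{prop}

\begin{proof}
Let $a=a_\alpha^s$ with $s>0$, and let $B$ be generated by $a$ and the
support of $\mu$. The values of $\beta$ are logarithms of rational numbers,
so $\beta=\sum_p\beta_p\log p$. Here each $\beta_p$ is a cocycle with integer
values, and $\sum_p|\beta_p|\log p\le2F$. Let $n_p=\int\beta_p(\cdot,a)$. By
Lemma~\ref{lemCocycle}, $n_p+\psi(xa)-\psi(x)$ is an integer for some real
function $\psi$. Thus $e^{2\pi i\psi}$ is an eigenfunction of $a$ with
eigenvalue $e^{-2\pi in_p}$. Since $a$ is mixing, $n_p\in\Z$.

Only finitely many $n_p$ are nonzero, as $\sum|n_p|\log p<\infty$. By
Proposition~\ref{propContraction},
$s\chi(a_\alpha)=\chi(a)=\sum n_p\log p$. So $s\chi(a_\alpha)$ lies in a
fixed countable set for all $s>0$, and $\chi(a_\alpha)=0$.
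\end{proof}

\section{Vanishing of the exponents: the nonarchimedean case}
\label{secFinite}

In this section $\Sigma_\infty=\emptyset$. The exponents can now be positive,
as they are for the action of $\ga$ on $G$ by conjugation. We show that a
large subgroup preserving $U$ prevents this.

\begin{prop}\label{propFinite}
Let $\Lambda\subseteq\ga$ be a Zariski dense subgroup which preserves $U$.
Suppose that $\chi(a_\alpha)=0$ for the simple roots of those $G_v$ in which
$\Lambda$ is bounded. Then $\chi(a_\alpha)=0$ for all simple roots.
\end{prop}

The idea is as follows. The cocycle $\beta$ is cohomologous to a character,
but it vanishes along the pieces of orbits which represent elements of
$\Lambda$. Orbits containing $n$ such pieces are rare. However, a second
moment estimate shows that their translates under a Levi subgroup fill a
definite part of $\X$. For the right parabolic subgroup and large $n$, the
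translation costs less than the $n$ pieces save.

\subsection{Double cosets}
Let $Z$ be the centralizer of the split torus of $G$ and $P$ the minimal
parabolic subgroup given by the positive roots. Let $Z^+\subset Z$ be the
dominant elements, and let $e^{\delta(z)}$ be the module of conjugation by
$z$ on the unipotent radical of $P$. We have $G=KZ^+K$. The number of double
cosets of length at most $t$ is polynomial in $t$, and
$|KzK/K|\le Ce^{\delta(z)}$ for $z\in Z^+$ \cite[I.1]{Wa}.

The Moy-Prasad filtration \cite{MP}, suitably indexed, gives a decreasing
family of open subgroups $J_t\subseteq K$, $t\ge0$, with
\[
[K:J_t]\le Ce^{Ct},\qquad g^{-1}J_{t+|g|}\,g\subseteq J_t\quad(g\in G).
\]
Each $J=J_t$ has an Iwahori factorization $J=J^-J^+$ with $J^+=J\cap P$. For
$z\in Z^+$ we have $zJ^-z^{-1}\subseteq J^-$ and $z^{-1}J^+z\subseteq J^+$.

\begin{lem}\label{lemMarkov}
Let $J=J_t$ and $y_1,\dots,y_m\in Z^+$. Let $f_1,\dots,f_{m+1}$ be
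nonnegative integrable functions on $\X$. Assume that $f_j$ is invariant
under $J\cap y_jJy_j^{-1}$ for $j\le m$, and that $f_{m+1}$ is invariant
under $J^+$. Put
\[
I=\int_\X\prod_{j=1}^{m+1}f_j(xy_1\cdots y_{j-1})\,dx .
\]
\begin{enumerate}[label=\textup{(\alph*)}]
\item $I\le C_J^m\prod_j\int f_j$, where $C_J$ depends only on $J$.
\item If all the $f_j$ are $J$-invariant and at most $1$, then
\[
\Bigl|I-\prod_j\int f_j\Bigr|\le C[K:J]\sum_je^{-\kappa|y_j|}.
\]
\end{enumerate}
\end{lem}

\begin{proof}
Put $\Phi(x)=\prod_{j\ge2}f_j(xy_2\cdots y_{j-1})$, so that
$I=\int f_1(xy_1^{-1})\Phi(x)\,dx$. The first factor is $J^-$-invariant and
$\Phi$ is $J^+$-invariant. Hence $\Phi$ may be replaced by
$e_{J^-}\Phi=e_J\Phi$. Since $\X/J$ is finite, $e_J\Phi\le C_J\int\Phi$, and
(a) follows by induction. For (b), apply Lemma~\ref{lemGap}(b) to $f_1$ and
$e_J\Phi$ and use induction.
\end{proof}

\subsection{The extremal parabolic subgroup}
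Let $a=a_\alpha$. The elements $q$ for which $\{a^{-n}qa^n\}_{n\ge0}$ is
bounded form a maximal parabolic subgroup $Q\supseteq P$ of $G$. Its Levi
factor $M$ is the centralizer of $a$. Let $e^{\delta_Q}$ be the module of $Q$
on its unipotent radical, and put $\delta_M=\delta-\delta_Q$ on $Z$. Note
that $\delta_Q(a)=\delta(a)$.

In \S\ref{ssecContraction} take $B$ dense in $G$. Then $U_g$ depends only on
$gK$, and every bounded subset of $G$ lies in $E'K$ for a finite
$E'\subset B$. Given $q\in Q$ and $E$, we can therefore find $E'$ with
$Y_{E'}(g)\subseteq Y_E(gq)$. Hence
\begin{equation}\label{eqQInvariant}
Y(gq)=Y(g)\qquad(g\in G,\ q\in Q),
\end{equation}
and \eqref{eqBeta} defines a cocycle on all of $Q$, which vanishes on
$K\cap Q$.

\begin{lem}\label{lemPsi}
Let $c=\chi(a)/\delta(a)$. There is a $(K\cap Q)$-invariant $\psi\in L^2_0$
such that for each $q\in Q$ and almost every $x$,
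\begin{equation}\label{eqPsi}
\beta(x,q)=c\,\delta_Q(q)+\psi(xq)-\psi(x).
\end{equation}
\end{lem}

\begin{proof}
The map $q\mapsto\int\beta(\cdot,q)$ is a continuous homomorphism $M\to\R$.
As $Q$ is maximal it is a multiple of $\delta_Q$, and the multiple is $c$ by
Proposition~\ref{propContraction}. So Lemma~\ref{lemCocycle} gives
\eqref{eqPsi} on $M$. Now let $u$ be in the unipotent radical, so that
$u_n=a^{-n}ua^n\to1$. For large $n$ we have
$\beta(x,u)+\beta(xu,a^n)=\beta(x,a^n)$, that is,
\[
\beta(x,u)-\psi(xu)+\psi(x)=\psi(xa^n)-\psi(xa^nu_n).
\]
The right side tends to $0$ in $L^2$. Thus \eqref{eqPsi} holds for $u$, and
so on all of $Q$. It implies the invariance of $\psi$.
\end{proof}

\subsection{Proof of Proposition~\ref{propFinite}}
Suppose that some exponent is positive. Choose $a=a_\alpha$ for which
$c=\chi(a)/\delta(a)$ is \emph{largest}, and let $Q$, $M$, $\psi$ be as
above. The root $\alpha$ belongs to a factor $G_v$ in which $\Lambda$ is
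unbounded. Let $b$ be the product of all the $a_{\alpha'}$. By subadditivity
and the choice of $a$, and because the rank is at least two,
\begin{equation}\label{eqExtremal}
\chi(b)\le c\,\delta(b),\qquad \delta_M(b)>0 .
\end{equation}

\emph{Step 1: the contribution of $\Lambda$.} We claim that there is $\eta>0$
with the following property. For every large $t$ there is $z\in Z^+$ such
that the measure $p$ of the set $\{x:F(x,z)=0\}$ satisfies
\begin{equation}\label{eqBad}
|z|\le t,\qquad \delta_Q(z)\ge\eta t,\qquad p\ge e^{\eta t-\delta(z)} .
\end{equation}

By the Tits alternative $\Lambda$ contains a nonabelian free group. It also
contains an element $y$ whose powers have linearly growing length in $G_v$.
Otherwise the absolutely irreducible group $\Ad\Lambda$ would have bounded
traces in $k_v$, and so would be bounded. For any $\gamma$, one of $\gamma$
and $\gamma y^m$ is at least half as long in $G_v$ as $y^m$. Hence for some
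$\epsilon>0$ and all large $t$ there are $e^{\epsilon t}$ elements of
$\Lambda$ with length at most $t/2$ in $G$ and at least $\epsilon t$ in
$G_v$. At least $e^{\epsilon t/2}$ of them lie in one double coset $KzK$. On
$Z^+$ the function $\delta_Q$ is comparable to the length in $G_v$, since a
fundamental weight of an irreducible root system is a positive combination of
all the simple roots. Finally, if $g\in K$ and $gz\in\Lambda K$, then
$U_g=U=U_{gz}$. Such $g$ make up a fraction $|\Lambda\cap KzK|/|KzK/K|$ of
$K$. This proves \eqref{eqBad}.

Let $f$ be the characteristic function of $\{x:F(x,z)=0\}$. It is invariant
under $K\cap zKz^{-1}\supseteq J_t$, and $p\ge e^{-Ct}$. By
Lemma~\ref{lemGap}(b) there is a constant $C_0$ with
\begin{equation}\label{eqPair}
\int f\cdot\pi(g)f\le
\begin{cases}2p^2&\text{if }|g|\ge C_0t,\\ p&\text{always.}\end{cases}
\end{equation}
Put $K_M=K\cap M$. For $h\in Z^+$ the index of $K_M\cap hK_Mh^{-1}$ in $K_M$
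is at least $e^{\delta_M(h)}$, as one sees by intersecting with the negative
unipotent subgroup of $M$. The ball of radius $C_0t$ meets only exponentially
many cosets of $K$. So there is a constant $C_1$ such that, for the Haar
probability measure on $K_M$,
\begin{equation}\label{eqReturn}
\operatorname{meas}\{u\in K_M:|h^{-1}uh|<C_0t\}\le
p\,e^{C_1t-\delta_M(h)}\qquad(h\in Z^+).
\end{equation}

\emph{Step 2: a weight on $\X$.} Fix an integer $n>C_1/\eta$. From now on
implied constants may depend on $n$ but not on $t$. Let $s$ be the least
integer with
\begin{equation}\label{eqS}
s\,\delta_M(b)\ge C_1t+n\bigl(\delta_Q(z)-\eta t\bigr).
\end{equation}
Then $s=O(t)$. Let $r=\lceil At\rceil$, where $A$ is a large constant to be
chosen. Put
\[
g_j=b^s(za^r)^j,\qquad w(x)=\prod_{j=0}^{n-1}f(xg_j).
\]
We claim that
\begin{equation}\label{eqMoments}
\int w\ge\tfrac12p^n,\qquad \|e_{K_M}w\|_2=O(p^n).
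\end{equation}

For $u\in K_M$ put $u_j=g_j^{-1}ug_j$. Since $a$ is central in $M$, we have
$u_j=h_j^{-1}uh_j$ with $h_j=b^sz^j$. Thus $|u_j|=O(t)$ for $j<n$, with a
constant independent of $A$. The functions $f_j=f\cdot\pi(u_j)f$ are
therefore invariant under $J_\tau$, where $\tau=O(t)$ is independent of $A$
and $u$. Moreover $w(x)w(xu)=\prod_jf_j(xg_j)$. Choose $A$ so large that the
error term of Lemma~\ref{lemMarkov}(b), for $J_\tau$ and $n-1$ steps $za^r$,
is at most $\frac12p^{2n}$. This gives the first inequality in
\eqref{eqMoments}. With \eqref{eqPair} it also gives
\[
\|e_{K_M}w\|_2^2=\int_{K_M}\int_\X w(x)w(xu)\,dx\,du
\le p^{2n}+2^np^{2n}\int_{K_M}p^{-\nu(u)}\,du,
\]
where $\nu(u)$ is the number of $j<n$ with $|u_j|<C_0t$. If $\nu(u)>0$, the
largest such $j$ satisfies $j+1\ge\nu(u)$. By \eqref{eqReturn},
\eqref{eqBad} and \eqref{eqS},
\begin{align*}
\int_{K_M}p^{-\nu(u)}\,du
&\le1+\sum_{j<n}p^{-j}e^{C_1t-s\delta_M(b)-j\delta_M(z)}\\
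&\le1+\sum_{j<n}e^{C_1t-s\delta_M(b)+j(\delta_Q(z)-\eta t)}\le1+n .
\end{align*}
This proves \eqref{eqMoments}.

\emph{Step 3: the contradiction.} If $w(x)\ne0$, then $\beta(xg_j,z)=0$ for
all $j<n$. The cocycle identity and \eqref{eqPsi} show that for almost every
such $x$,
\begin{equation}\label{eqKey}
c\,\delta_Q(g_n)\le F(x,b^s)+\sum_{j<n}F(xg_jz,a^r)+|\psi(xg_n)|+|\psi(x)| .
\end{equation}
Integrate this against the probability density $w/\int w$. As $\psi$ is
$K_M$-invariant, $\int w|\psi|\le\|e_{K_M}w\|_2\|\psi\|_2$. So the last term
contributes $O(1)$, by \eqref{eqMoments}.

For the other terms use Lemma~\ref{lemMarkov}(a), with $J=J_0$ and the steps
$b^s,z,a^r,\dots,z,a^r$. Attach the function $f$ to each step $z$. Attach
one more function, namely $|F(\cdot,b^s)-s\chi(b)|$ to the first step, or
$|F(\cdot,a^r)-r\chi(a)|$ to one of the steps $a^r$, or $|\psi|$ to the end.
These have the required invariance. By Kingman's subadditive ergodic theorem
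the integrals of the first two are $o(t)$ as $t\to\infty$. Thus \eqref{eqKey}
yields
\[
c\bigl(s\delta_Q(b)+n\delta_Q(z)+nr\delta(a)\bigr)
\le s\chi(b)+nr\chi(a)+o(t).
\]
Now use $\chi(a)=c\delta(a)$, \eqref{eqExtremal} and the definition of $s$,
and divide by $c$:
\[
n\delta_Q(z)\le s\delta_M(b)+o(t)\le n\delta_Q(z)+(C_1-n\eta)t+o(t).
\]
Since $n\eta>C_1$, this is false for large $t$. \qed

\section{The commensurated subgroups}\label{secMain}

Here $\ga$ may have torsion. We state the main theorem and draw two
consequences. The proof occupies \S\ref{secProof}.

\begin{thm}\label{thmMain}
Suppose that $S\rank\G\ge2$ and let $\ga\subset\G(k)$ be $S$-arithmetic. Then
every commensurated subgroup of $\ga$ is finite, or is $S'$-arithmetic for
some $S'$ with $S_\infty\subseteq S'\subseteq S$.
\end{thm}

Equivalently, an infinite commensurated subgroup is commensurable with
$\ga_T$ for an admissible $T$. Let $X_v$ denote the building of $G_v$.

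\begin{cor}\label{corCompletion}
Let $\varphi\colon\ga\to L$ be a homomorphism with dense image in a totally
disconnected locally compact group. Then either $L$ is discrete and $\varphi$
has finite kernel, or the quotient of $L$ by a compact normal subgroup is
isomorphic to $G_{\Sigma\setminus T}$ modulo its center, for some admissible
$T$.
\end{cor}

\begin{proof}
Let $V\subset L$ be a compact open subgroup. Then $\varphi^{-1}(V)$ is
commensurated and has dense image in $V$. If it is finite, we are in the
first case. Otherwise it is commensurable with some $\ga_T$. The closure of
$\ga$ in $L\times G_{\Sigma\setminus T}$ then maps properly, hence
surjectively, to both factors. The largest compact normal subgroup of
$G_{\Sigma\setminus T}$ is its center, and the corollary follows.
\end{proof}

\begin{cor}
Let $\ga$ act on a connected, locally finite simplicial complex with finitely
many orbits of simplices. Then either the action is proper, or the complex is
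quasi-isometric to $\prod_{v\in\Sigma\setminus T}X_v$ for some admissible
$T$, by a map which is equivariant up to bounded error.
\end{cor}

\begin{proof}
The stabilizer $\Lambda$ of a vertex is commensurated. The complex is
quasi-isometric to $\ga/\Lambda$ with any invariant structure of a connected
locally finite graph. Up to quasi-isometry this depends only on the
commensurability class of $\Lambda$. For $\Lambda=\ga_T$ one obtains the
product of the buildings.
\end{proof}

\section{Proof of the main theorem}\label{secProof}

After passing to subgroups of finite index we may assume that $\ga$ is
torsion-free. Let $\Lambda$ be an infinite commensurated subgroup. We first
reduce to the case $\Lambda\subseteq\ga_T$, with $\Lambda$ unbounded at every
place of $T$. The theorem then says that a certain totally disconnected group
$N$ is compact. We show that $N$ has property (T), and combine this with the
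vanishing of the exponents.

\subsection{Reduction to a subgroup of $\ga_T$}

The identity component of the Zariski closure of $\Lambda$ is normalized by
$\ga$, so $\Lambda$ is Zariski dense. In the same way, the Lie algebra of the
closure of $\Lambda$ in a real or $p$-adic factor of $G$ is an ideal. It has
nonzero image in each simple factor in which $\Lambda$ is bounded. Two
facts follow. First, $\Lambda$ is unbounded in $G_v$ for every
$v\in\Sigma_\infty$. Second, if $\Lambda\subseteq\ga_T$, then the closure of
$\Lambda$ in $H'$ is open. (Treat each residue characteristic $p$ separately;
a closed subgroup of a product of pro-$p$ groups for distinct $p$ is the
product of its projections.)

The closure of the image of $\ga$ in $\Sym(\ga/\Lambda)$, for the topology of
pointwise convergence, is totally disconnected and locally compact. The
closure of the image of $\Lambda$ is a compact open subgroup, whose preimage
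in $\ga$ is $\Lambda$ \cite[\S3]{SW}. For the action of $\ga$ by conjugation
we have $\ell(\gamma)=\log[\Lambda:\Lambda\cap\gamma\Lambda\gamma^{-1}]$.

\begin{lem}\label{lemMeets}
If $T=\Sigma_\infty$ is nonempty, then $\Lambda\cap\ga_T$ is infinite.
\end{lem}

\begin{proof}
First we check that the conjugation action of $\ga_T$ on
$\ell^2(\ga\setminus\{1\})$ has no almost invariant vectors. Fix $v\in T$,
and send $y\ne1$ to the real line spanned by the traceless part of the
$k_v$-linear map $\Ad y$. Almost invariant vectors would give a
$\ga_T$-invariant probability measure on the projective space of traceless
endomorphisms. By Furstenberg's lemma and Borel density \cite[\S3.2]{Zi},
such a measure is carried by the fixed points of $G_v$. By Schur's lemma
there are none. So Lemma~\ref{lemWalk} gives $q<1$ such that, for all
$y,y'\ne1$, the probability that $\gamma_n^{-1}y\gamma_n=y'$ is at most
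$q^n$.

Suppose that $\Lambda\cap\ga_T=1$. Then each coset of $K'$ in $H'$ contains
at most one element of $\Lambda$. Fix a free subgroup of rank two in
$\Lambda$. If $\gamma\in\ga_T$ and $\ell(\gamma)<m\log3$, two elements of the
ball of radius $m$ in this free group lie in the same coset of
$\Lambda\cap\gamma\Lambda\gamma^{-1}$. So there is $y\ne1$ in the ball of
radius $2m$ with $y'=\gamma^{-1}y\gamma\in\Lambda$. The image of $y'$ in $H'$
lies in $K'yK'$. Hence $(y,y')$ belongs to a set of at most $e^{Cm}$ pairs,
independent of $\gamma$. Take $m=\lceil\epsilon n\rceil$ with $\epsilon$
small. The probability that $\ell(\gamma_n)<\epsilon n$ is then at most
$e^{Cm}q^n$, which tends to $0$. This contradicts
Proposition~\ref{propInfinite} and Lemma~\ref{lemZero}.
\end{proof}

We will prove the following.

\begin{prop}\label{propCore}
Let $T=\Sigma_\infty$ if this set is nonempty, and let $T$ be any admissible
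set otherwise. Suppose that $\Lambda\subseteq\ga_T$ is commensurated by $\ga$
and unbounded in $G_v$ for every $v\in T$. Then $\Lambda$ has finite index in
$\ga_T$.
\end{prop}

This implies Theorem~\ref{thmMain}. If $\Sigma_\infty=\emptyset$, let $T$ be
the set of places at which $\Lambda$ is unbounded. Then $\Lambda\cap\ga_T$
has finite index in $\Lambda$, and the proposition applies to it. If
$T=\Sigma_\infty\ne\emptyset$, Lemma~\ref{lemMeets} and the proposition show
that $\Lambda\cap\ga_T$ has finite index in $\ga_T$. The closure $O$ of
$\Lambda$ in $H'$ is then open, and $\ga\cap O\subseteq\Lambda\ga_T$. So
$\Lambda$ has finite index in $\ga\cap O$. A proper open subgroup of $G_v$ is
compact \cite{Pr}, and is not normal. Therefore $O$ is the product of some of
the $G_v$ and a compact open subgroup of the product of the others. This
means that $\ga\cap O$ is $S'$-arithmetic for some $S'$.

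\subsection{The completion}\label{ssecCompletion}

Let $\Lambda$ be as in Proposition~\ref{propCore}. Let $L$ be the closure of
$\ga$ in $\Sym(\ga/\Lambda)\times H'$. By \ref{A1} we may assume that $\ga$
embeds in $L$. The closure $U$ of $\Lambda$ is compact and open, and
$\ga\cap U=\Lambda$. The projection $\theta\colon L\to H'$ is open and
surjective. Put
\[
N=\ker\theta,\qquad L_0=\theta^{-1}(K').
\]
The group $L_0$ is the closure of $\ga_T$. It is compactly generated, and
$L_0/N$ is compact. Since $[\ga_T:\Lambda]=[L_0:U]$, we must show that $N$ is
compact.

Let $L_0$ act continuously by affine isometries on a Banach space, and let
$p_V$ denote averaging over a compact open subgroup $V$. If $W\subseteq V$ is
an open subgroup, write $V=\coprod_{i=1}^mWy_i$ with $y_i\in\ga_T$. Then
\begin{equation}\label{eqAverage}
p_V\xi=\frac1m\sum_ip_W(y_i\xi).
\end{equation}

\begin{lem}\label{lemDense}
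If the points $\xi_n$ are almost fixed by $\ga_T$, then the points $p_U\xi_n$
are almost fixed by $L_0$, uniformly on compact sets.
\end{lem}

\begin{proof}
Let $\gamma\in\ga_T$, $V=\gamma U\gamma^{-1}$ and $W=U\cap V$. By
\eqref{eqAverage}, both $p_U\xi_n$ and $\gamma p_U\xi_n=p_V\gamma\xi_n$ are
asymptotic to $p_W\xi_n$. A compact subset of $L_0$ lies in finitely many
cosets $\gamma U$.
\end{proof}

\subsection{Property (T)}\label{ssecT}

\begin{prop}\label{propT}
The groups $L_0$ and $N$ have property \textup{(T)}.
\end{prop}

As $N$ is normal and cocompact in $L_0$, it suffices to treat $L_0$
\cite[\S1.7]{BHV}.

\begin{proof}[Proof when $H$ has rank at least two]
If $T$ is a single place, then $\ga_T$ has property (T) and so does $L_0$.
Suppose that $|T|\ge2$ and that $L_0$ does not have property (T). By
\cite[Theorem~6.1]{Sh}, some unitary representation of $L_0$ has nonzero
reduced first cohomology. By Lemma~\ref{lemDense} the same is true of its
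restriction to $\ga_T$. By \cite[Theorem~4.1]{Sh}, there is a closed
$\ga_T$-invariant subspace on which the action extends to a continuous
representation of some $G_v$, $v\in T$, with nonzero first cohomology. Since
$\Hom(G_v,\R)=0$, we may assume that it has no $G_v$-invariant vectors. This
subspace is $L_0$-invariant, so it contains a nonzero vector fixed by an open
subgroup of $U$. That vector is fixed by a subgroup of finite index in
$\Lambda$, which is unbounded in $G_v$. This contradicts \ref{A3}.
\end{proof}

For the rest of \S\ref{ssecT}, $H$ has rank one, so that $H'$ is noncompact.
We will construct an operator which halves the displacement of an almost
invariant vector. Fix a continuous probability density $\phi$ on $H$ with
compact support.

\begin{lem}\label{lemField}
There is a Borel family $(V_h)_{h\in H}$ of compact open subgroups of $L_0$,
with $V_{\gamma h}=\gamma V_h\gamma^{-1}$ for $\gamma\in\ga_T$, such that:
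\begin{enumerate}[label=\textup{(\alph*)}]
\item it takes finitely many values on each compact set, and finitely many
values up to conjugation by $\ga_T$;
\item for some compact $\Omega_0\subset H$, we have $V_{hs}=V_h$ whenever
$h\notin\ga_T\Omega_0$ and $s\in\Delta$.
\end{enumerate}
\end{lem}

\begin{proof}
If $\ga_T$ is cocompact, put $V_h=\gamma U\gamma^{-1}$ for $h\in\gamma D_T$.
Otherwise $H$ is a Lie group, and $\ga_T$ acts cocompactly on the complement
of a family of disjoint horoballs, which form finitely many orbits. Use the
same formula over this complement, and take $V_h$ constant over each
horoball. For this we need the stabilizer of a horoball to normalize a
compact open subgroup of $L$, which we then intersect with $L_0$. By
\ref{B1} it is enough that $\ell$, for the action of $\ga$ on $L$, be bounded
on the stabilizer.

Up to finite index the stabilizer is a finite product of cyclic groups
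generated by unipotent elements $u$. By \ref{A2}, $\ell(u^n)=O(\log n)$. By
\cite{Wi}, there is a compact open subgroup $V$ such that
$\log[V:V\cap u^nVu^{-n}]$ is proportional to $n$ for $n\ge0$. Hence $u$
normalizes $V$, and $\ell$ is bounded on $\langle u\rangle$.
\end{proof}

\begin{lem}\label{lemMixing}
Let $1\ne y\in\ga_T$, let $\Omega\subset H$ be compact, and let $\eta>0$.
There is an $n$ such that, for every unitary representation $\rho$ of $H$,
every vector $f$, and all $h_1,h_2\in\Omega$,
\[
\Bigl\|\frac1n\sum_{i<n}\bigl(\rho(y^ih_1)-\rho(y^ih_2)\bigr)\rho(\phi)f\Bigr\|
\le\eta\,\sup_{s\in\Delta}\|\rho(s)f-f\| .
\]
\end{lem}

\begin{proof}
The left side does not increase when $n$ is doubled. Suppose that the
inequality fails for every $n=2^r$, with data $\rho_r,f_r$ normalized so that
the supremum is $1$. The cocycles $h\mapsto(\rho_r(h)-1)\rho_r(\phi)f_r$ are
locally bounded and equicontinuous. An ultralimit is a continuous cocycle
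$\sigma$, for a representation $\rho$ on the closed span of its values. There
are $h_1,h_2$ such that the averages of
$\rho(y^i)(\sigma(h_1)-\sigma(h_2))$ over $i<2^r$ have norm at least $\eta$
for all $r$. But $\rho$ has no invariant vectors, since $\Hom(H,\R)=0$. By
\ref{A3} neither has $\rho(y)$, and this contradicts the mean ergodic
theorem.
\end{proof}

Let $\Pi$ be a unitary representation of $L$, and let $\rho$ be the
representation of $G$ induced from $\Pi|_\ga$. Let $\FF$ be its subspace of
bounded functions $f\colon G\to\Pi$, where $f(\gamma g)=\Pi(\gamma)f(g)$. The
group $L_0$ acts on $\VV=L^2(K',\Pi)$ by
$(l\xi)(u)=\Pi(l)\xi(\theta(l)^{-1}u)$. By restriction to $H\times K'$ we
regard $f\in\FF$ as a $\ga_T$-equivariant map $h\mapsto f(h)$ from $H$ to
$\VV$. Define
\[
(\PP f)(h)=p_{V_h}f(h),\qquad
\EE(f)=\sup_{s\in\Delta}\|D_sf\|_{L^4(\X)},
\]
where $D_sf(\ga g)=\|f(gs)-f(g)\|$. The seminorm $\EE$ is invariant under
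$\rho(H')$. For $s$ in any compact subset of $H$, $\|D_sf\|_4$ is at most a
constant times $\EE(f)$. The exponent $4$ is used to control the cusps.

\begin{lem}\label{lemContract}
There are $m_1,\dots,m_d\in H'$ such that the operator
\[
\TT=\frac1d\sum_{j=1}^d\rho(m_j)^{-1}\,\PP\,\rho(m_j)\rho(\phi)
\]
satisfies $\EE(\TT f)\le\frac12\EE(f)$ for all $f\in\FF$.
\end{lem}

\begin{proof}
Let $\eta,\epsilon>0$ be small; $\epsilon$ will be chosen last. By
Lemma~\ref{lemGap}(b), the projections $\pi(m_j)^{-1}e_{K'}\pi(m_j)$ are
nearly orthogonal on $L^2_0$ when the $m_j$ are far apart. So we can choose
$d$ and the $m_j$ such that
\begin{equation}\label{eqHecke}
\frac1d\sum_j\Bigl\|e_{K'}\pi(m_j)\Phi-\int\Phi\Bigr\|_2^2
\le\epsilon\|\Phi\|_2^2\qquad(\Phi\in L^2(\X)).
\end{equation}
Let $\EE(f)\le1$, and put $f_j=\rho(m_j)f$ and $g_j=\rho(\phi)f_j$. Note that
\begin{equation}\label{eqNorm}
\|f_j(hs)-f_j(h)\|_\VV^2=\bigl(e_{K'}\pi(m_j)(D_sf)^2\bigr)(h),
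\end{equation}
and likewise for $g_j$ and $\rho(\phi)f$.

Fix $s\in\Delta$ and put $\omega_j(h)=\|\PP g_j(hs)-\PP g_j(h)\|_\VV$. The
vector in this norm is fixed by $V_h\cap V_{hs}$, whose image in $K'$ has
bounded index. Its norm at each point of $K'$ is therefore at most
$C\omega_j(h)$. Hence
\[
\|D_s\TT f\|_4^4\le\frac Cd\sum_j\int_{\ga_T\backslash H}\omega_j^4 .
\]
Here and below $C$ is independent of $\eta$, $\epsilon$, $f$ and $s$. Choose
a compact set $\Omega\supseteq\Omega_0$ whose image in $\ga_T\backslash H$
has measure at least $1-\eta$.

Outside $\ga_T\Omega$ we have $\omega_j(h)\le\|g_j(hs)-g_j(h)\|$. By
\eqref{eqNorm} and \eqref{eqHecke}, this region contributes at most
$C(\eta+\epsilon)$.

Now let $h\in\Omega$. Choose an open subgroup $W\subseteq U$ contained in all
the $V_{h'}$, $h'\in\Omega\Delta$. Apply \eqref{eqAverage} to $V_h$ and
$V_{hs}$, and use the equivariance of $g_j$. This gives a compact set
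$\Omega_1$, depending only on $\Omega$, with
\[
\omega_j(h)\le3\sup_{h_1,h_2\in\Omega_1}\|p_W(g_j(h_1)-g_j(h_2))\| .
\]
Choose $1\ne y\in\Lambda\cap W$, and take $n$ from Lemma~\ref{lemMixing} for
$y$, $\Omega_1$ and $\eta$. Since $p_Wy=p_W$,
\[
\|p_W(g_j(h_1)-g_j(h_2))\|
\le\Bigl\|\frac1n\sum_{i<n}\bigl(g_j(y^ih_1)-g_j(y^ih_2)\bigr)\Bigr\|
=\Bigl\|\int_Hc\,f_j\Bigr\| .
\]
Here $c$ is the corresponding combination of left translates of $\phi$. It
is bounded, has integral zero, and is supported in a compact set $\Omega_2$
depending only on $\eta$. By the choice of $n$, $\|\rho(c)f\|\le\eta$. For
any locally square integrable map $\xi$ from $H$ to a Hilbert space,
\begin{equation}\label{eqPolar}
\Bigl\|\int c\,\xi\Bigr\|^2
=-\frac12\iint c(u)c(u')\,\|\xi(u)-\xi(u')\|^2\,du\,du' .
\end{equation}
Apply this to $f_j$ and to $u\mapsto\rho(u)f$. We get
$\omega_j(h)^2\le9\eta^2+CR_j$, where
\[
R_j=\iint_{\Omega_2\times\Omega_2}
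\Bigl|\,\|f_j(u)-f_j(u')\|^2-\|\rho(u)f-\rho(u')f\|^2\Bigr|\,du\,du' .
\]
Write $u'=us'$, and apply \eqref{eqNorm} and \eqref{eqHecke} to
$\Phi=(D_{s'}f)^2$ for each $s'$. This shows that
$\frac1d\sum R_j^2\le C_\eta\epsilon$. Altogether
$\|D_s\TT f\|_4^4\le C\eta+C'_\eta\epsilon$, which is at most $\frac1{16}$
for suitable $\eta$ and $\epsilon$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{propT} when $H$ has rank one]
Suppose that $L_0$ has almost invariant vectors in $\Pi$. We show that $N$
has a nonzero invariant vector. This suffices: by inducing from $L_0$ to $L$
we deduce that the pair $(L_0,N)$ has property (T), and $L_0/N$ is compact.

Choose unit vectors $\xi_i\in\Pi$ which are almost invariant under $L_0$ and
fixed by $U$. Define $f_i\in\FF$ to be $\Pi(\gamma)\xi_i$ on
$\gamma(D_T\times K')$. Then $f_i$ has norm $1$ at every point, and
$\EE(f_i)\to0$.

Call a subset of $\FF$ \emph{uniformly smooth} if, for each compact
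$\Omega\subset H$ and each $m\in H'$, a single open subgroup of $L_0$ fixes
$(\rho(m)f)(h)$ for all $f$ in the subset and almost all $h\in\Omega$. Cover
$K'm$ by finitely many cosets $\gamma K'$ with $\gamma\in\ga$. One then sees
from Lemma~\ref{lemField}(a) that $\PP\FF$ is uniformly smooth, and likewise
$\{f_i\}$. Hence $\mathcal S=\TT\FF\cup\{f_i\}$ is uniformly smooth, and so
is $\rho(\phi)\mathcal S$.

Let $f\in\mathcal S$ and $g=\rho(m_j)\rho(\phi)f$, and let $h$ lie in a
compact set $\Omega$. Then $\PP g(h)-g(h)=(p_{V_h}-p_W)g(h)$ for an open
subgroup $W$ independent of $f$. By \eqref{eqAverage} and \eqref{eqPolar},
this has norm at most $C_\Omega\EE(f)$. Also
$\|\rho(\phi)f-f\|\le C\EE(f)$. Thus for each compact
$\mathcal Y\subset\X$,
\[
\|\TT f-f\|_{L^2(\mathcal Y)}\le C_{\mathcal Y}\,\EE(f)
\qquad(f\in\mathcal S).
\]
By Lemma~\ref{lemContract}, $\TT^nf_i$ converges locally in $L^2$ as
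$n\to\infty$. The limit is $H$-invariant, and on $\mathcal Y$ it is within
$2C_{\mathcal Y}\EE(f_i)$ of $f_i$. For large $i$ it is therefore a nonzero
constant map $H\to\VV$. Its value is fixed by $\ga_T$, hence by $L_0$. As a
representation of $N$, $\VV$ is a multiple of $\Pi$. So $N$ has a nonzero
invariant vector in $\Pi$.
\end{proof}

\subsection{Proof of Proposition~\ref{propCore}}

The group $L$, and so $\ga$, acts by conjugation on $\overline N=N/\Rad N$.
The image of $U\cap N$ is a compact open subgroup preserved by $\Lambda$.

\begin{lem}
For this action, $\chi(a_\alpha)=0$ for all simple roots of $H$.
\end{lem}

\begin{proof}
If $\Sigma_\infty\ne\emptyset$ this is Proposition~\ref{propInfinite}.
Otherwise, by Proposition~\ref{propFinite}, it is enough to show that
$\chi(a_\alpha)=0$ when $\alpha$ is a simple root of $H'$. By
\eqref{eqQInvariant}, $Y$ is then a $\ga$-equivariant map from $G/Q$ to the
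closed subgroups of $\overline N$, and $G$ acts on $G/Q$ through $H'$.

For a compact open subset $O\subset\overline N$, let $E_O\subseteq G/Q$ be
the Borel set where $Y$ meets $O$. Then
$\gamma E_O=E_{\gamma O\gamma^{-1}}$ for $\gamma\in\ga$. Let $l\in N$, and
choose $\gamma_i\in\ga$ tending to $l$. For large $i$ we have
$\gamma_iO\gamma_i^{-1}=lOl^{-1}$. Also $\gamma_i\to1$ in $H'$, so
$\gamma_iE_O\to E_O$ in measure. Thus $E_{lOl^{-1}}=E_O$ up to a null set.
There are only countably many $O$, and $N$ is separable. So $Y(g)$ is normal
in $\overline N$ for almost every $g$. It is locally elliptic, being closed
in $\overline{Y_E(g)}$. By \ref{B2} it is trivial, and
Proposition~\ref{propContraction} gives $\chi(a_\alpha)=0$.
\end{proof}

By Lemma~\ref{lemZero}, $\ga_T$ has almost invariant unit vectors
$\xi_n\in L^2(\overline N)$. Apply Lemma~\ref{lemDense} to the probability
densities $|\xi_n|^2\in L^1(\overline N)$. It shows that the unit vectors
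$(p_U|\xi_n|^2)^{1/2}$ are almost invariant under $L_0$. By
Proposition~\ref{propT} there is a unit vector $\xi\in L^2(\overline N)$
invariant under conjugation. The matrix coefficient of $\xi$ in the left
regular representation of $\overline N$ is continuous, invariant under
conjugation, equal to $1$ at the identity, and zero at infinity. So
$\overline N$ has a compact invariant neighborhood $\Omega$ of $1$. If
$V\subseteq\Omega$ is a compact open subgroup, all the indices
$[V:V\cap lVl^{-1}]$ are at most
$\operatorname{vol}(\Omega^2)/\operatorname{vol}(V)$. By \ref{B1},
$\overline N$ has a compact open normal subgroup. This is trivial by
\ref{B2}, so $\overline N$ is discrete.

Since $\overline N$ has property (T), it is finitely generated. The kernel of
the action of $L$ on $\overline N$ is therefore open. It meets $\ga$ in an
infinite normal subgroup, which has finite index by \ref{A1}. Hence the
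center of $\overline N$ has finite index, and property (T) forces
$\overline N$ to be finite. By \ref{B2}, $N=\Rad N$. But $N$ is compactly
generated by Proposition~\ref{propT}, so it is compact. This proves
Proposition~\ref{propCore} and Theorem~\ref{thmMain}. \qed

\section{Appendix}

\subsection{The congruence subgroup kernel and the fundamental group}

For $S_\infty\subseteq S'\subseteq S$, let $\widehat G_{S'}(a)$ and
$\widehat G_{S'}(c)$ be the completions of $\G(k)$ for the topologies defined
by the $S'$-arithmetic and by the $S'$-congruence subgroups. The congruence
subgroup kernel $C(S',\G)$ is the kernel of
$\widehat G_{S'}(a)\to\widehat G_{S'}(c)$. Let $\ga$ be an $S$-congruence
subgroup, with $S\rank\G\ge2$. Its closures in the two completions form an
exact sequence
\[
1\to C(S',\G)\to\widehat\ga_{S'}(a)\to\widehat\ga_{S'}(c)\to1 ,
\]
and $\widehat\ga_{S'}(c)$ is the closure of $\ga$ in the adelic points of
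$\G$ away from $S'$.

Let $\varphi$ be any homomorphism from $\ga$ to a totally disconnected
locally compact group, other than one with finite kernel and discrete image.
By Theorem~\ref{thmMain} there is an $S'$ such that the preimage of every
compact open subgroup is $S'$-arithmetic. Therefore $\varphi$ extends
continuously to $\widehat\ga_{S'}(a)$. It extends to the adelic closure
$\widehat\ga_{S'}(c)$ if and only if this extension is trivial on $C(S',\G)$.

Suppose now that $k\rank\G>0$ and $S'\rank\G\ge2$. The Appendix of
\c{}\cite{JMSS} identifies $C(S',\G)$ with the fundamental group of the
reductive Borel-Serre compactification associated to a suitable small
$S'$-congruence subgroup, and this group is finite. So the only obstruction
to extending $\varphi$ to the adelic closure of $\ga$ is a homomorphism
defined on that fundamental group. Shalom and Willis
\cite[Theorem~1.4]{SW} obtained an extension theorem of this kind for
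Chevalley groups.

\end{document}
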